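\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\La}{\Lambda}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bsq}{\hfill\rule{.8ex}{.9ex}\medskip}

\begin{document}
\begin{center}
{\Large\bf The Folded Antipode Construction for Sphere Packings}\\
\vspace{1.5\baselineskip}
{\bf Summary}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

The antipode construction superimposes neighboring layers of a lattice, at the cost of shrinking the spheres. We generalize it by allowing the layers to be moved first, which can remove this cost. The result is a 31-dimensional lattice of center density $\sqrt2$, about 17\% denser than any packing previously known, and a 30-dimensional lattice about 52\% denser than any lattice previously known.

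\section{Introduction}

Conway and Sloane \cite{CS96} introduced the antipode construction to explain Vardy's 20-dimensional packing \cite{V95}, and used it to set records in dimensions 22 and 44--47. Chen, Hu, Li, Wang and Wu \cite{Chen} have since obtained records from the same theorem in dimensions 19--21, 23, 44, 45 and 47, and Dorofeev, Sun and Wang \cite{DSW} in dimension 43 (along with cross-sections in dimensions 38--42).

Other methods have been used between dimensions 24 and 32. Vardy \cite{V99} set records in dimensions 27--30 with pairs of orthogonal codes, and Kummer \cite{Ku} has just improved dimension 26. In dimension 31 the record has remained with $Q_{31}$, a section of Quebbemann's lattice $Q_{32}$ \cite{Q87}; see the tables \cite{Cohn,NS,Zu}.

We will prove a more general form of the antipode theorem and use it to break this record. We will also show that the new packing is the densest in a natural family. The densities in dimensions 20, 22 and 44--47 are not improved here. Our terminology is that of \cite{SPLAG}; in particular the norm of a vector is its squared length.

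\section{The folded antipode construction}

The antipode construction takes some layers of a lattice that lie close together and projects them orthogonally onto one another. We allow them to be placed in any way in an auxiliary space, and we take advantage of layers that contain no minimal vectors. (Describing a packing by the positions of translates of a fixed sublattice is an idea from \cite{CS95}.)

Let $\La$ be a lattice of minimal norm $\mu$ spanning an orthogonal sum $U\oplus V$, and suppose that $L=\La\cap V$ has rank $l=\dim V\ge1$. Write $\pi_U,\pi_V$ for the orthogonal projections and put $M=\pi_U(\La)$. For $u\in M$ the {\em excess} of the layer over $u$ is
\[
e(u)=\min\{|w|^2 : w\in\La,\ w\ne0,\ \pi_U(w)=u\}-\mu\ \ge 0 .
\]
A {\em fold} is a map $\phi$ from a subset $S$ of $M$ to a space $\RR^j$, $j\ge0$, such that
\begin{equation}\label{eq1}
|u-u'|^2-|\phi(u)-\phi(u')|^2\ \le\ \beta+e(u-u')\qquad\mbox{for all } u,u'\in S ,
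\end{equation}
where $\beta$ is a constant with $0\le\beta<\mu$. We assume that the points $\phi(u)$, counted with multiplicity, have a density: the number of them in a large cube is asymptotic to $\sigma$ times its volume. (If $j=0$ we take $S$ finite and $\sigma=|S|$.) Set
\[
\sA(S,\phi)=\{(\pi_V(w),\ \phi(\pi_U(w))) : w\in\La,\ \pi_U(w)\in S\}\ \subset\ V\oplus\RR^j .
\]

\begin{theorem}\label{th1}
The points of $\sA(S,\phi)$ are the centers of a packing of spheres of radius $\rho=\frac12\sqrt{\mu-\beta}$ in dimension $l+j$, with center density
\begin{equation}\label{eq2}
\delta=\frac{\sigma\,\rho^{\,l+j}}{\sqrt{\det L}} .
\end{equation}
\end{theorem}

\noindent{\bf Proof.}
Let $w\neq w'$ be points of $\La$ lying over $u,u'\in S$. Since $|w-w'|^2\ge\mu+e(u-u')$, the squared distance between their images is
\[
|w-w'|^2-|u-u'|^2+|\phi(u)-\phi(u')|^2\ \ge\ \mu-\beta ,
\]
by (\ref{eq1}). Each $u\in S$ contributes one translate of $L$, placed over $\phi(u)$, so there are $\sigma/\sqrt{\det L}$ centers per unit volume. \bsq

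Taking $j=0$ and discarding the term $e(u-u')$ gives Theorem~1 of \cite{CS96}. In that theorem $\beta$ must be positive as soon as two layers are used, and the density is then multiplied by $(1-\beta/\mu)^{l/2}$. With (\ref{eq1}) we can superimpose two layers and still have $\beta=0$, so that the density is exactly doubled. This leads to the following lattices.

\begin{theorem}\label{th2}
For $1\le j\le 7$ there is a lattice $F_{24+j}$ of dimension $24+j$ and center density $2^{(j-6)/2}$. In particular $F_{31}$ has center density $\sqrt2$.
\end{theorem}

\noindent{\bf Proof.}
We use a 32-dimensional lattice $\La\subset\ZZ^{32}$ with $\mu=32$, which is defined in \S3. Let $V$ be the space of the first 24 coordinates and $U$ that of the last 8. Lemma~\ref{le2} below shows that
\begin{itemize}
\item[(a)] $\sqrt{\det L}=2^{39}$;
\item[(b)] $M$ consists of the vectors of $\ZZ^8$ whose coordinates have equal parity and sum to a multiple of 4;
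\item[(c)] $e(u)\ge|u|^2-8$ if the coordinates of $u$ are odd, and $e(\pm(1^8))\ge8$.
\end{itemize}
Take
\[
S=\{u\in M: u_{j+1}=\cdots=u_8\in\{0,1\}\},\qquad
\phi(u)=(u_1-u_8,\ldots,u_j-u_8).
\]
By (b), $S$ consists of the points $(t,0^{8-j})$ and $(t,0^{8-j})+(1^8)$, where $t$ runs through the lattice $2D_j$ of vectors with even coordinates whose sum is a multiple of 4. Both points are sent to $t$. A fundamental region of $2D_j$ has volume $2^{j+1}$, so $\sigma=2^{-j}$.

We check (\ref{eq1}) with $\beta=0$. If $u_8=u'_8$ its left side is zero. Otherwise $u-u'=\pm v$ with $v=(t,0^{8-j})+(1^8)$ and $t\in 2D_j$, and the left side is $|v|^2-|t|^2$. When $t\ne0$ we have $|t|^2\ge8$, and the first part of (c) applies. When $t=0$ the left side is 8, and the second part applies. So $\rho=\sqrt8$, and (\ref{eq2}) gives
\[
\delta=2^{-j}\cdot 8^{(24+j)/2}\cdot2^{-39}=2^{(j-6)/2}.
\]
That $F_{24+j}=\sA(S,\phi)$ is a lattice is Lemma~\ref{le3}. \bsq

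\paragraph{Dimension 31.}
The lattice $F_{31}$ has minimal norm 32, determinant $2^{92}$ and center density
\[
\sqrt2=1.4142\ldots ,
\]
against $3^{15}2^{-23.5}=1.2095\ldots$ for $Q_{31}$. It follows that Hermite's constant satisfies $\gamma_{31}\ge4\cdot2^{1/31}=4.090\ldots$.

The fold is what produces the record. The original construction, applied to the same two layers $x_{32}=0,1$ of $\La$, needs $\beta=1$ and gives only $\sqrt2\,(31/32)^{15.5}=.864\ldots$. The map $\phi$ projects along $(0^{24},1^8)$ instead of along the last coordinate axis.

The doubling is closely related to Vardy's \cite{V99}, and both rest on the congruence modulo 8 in Leech's lattice \cite{Le67}. Vardy shifts the second half of the packing in every coordinate, and needs two mutually orthogonal codes. At length 31 these cannot both have dimension 16. Our shift affects only 24 coordinates, and orthogonality is needed only for a 10-dimensional subcode.

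\paragraph{Dimensions 30 and 29.}
The center densities of $F_{30}$ and $F_{29}$ are $1$ and $1/\sqrt2$. These equal the densities of the nonlattice packings in \cite{V99}. The best published values for lattices are $3^{13.5}2^{-22}=.6583\ldots$ for $Q_{30}$ and $1/\sqrt3=.5773\ldots$ for Bacher's 29-dimensional lattice \cite{Ba,NS}.

\section{The 32-dimensional lattice}

We will now define $\La$ and prove the facts used above. It comes from a $[32,17,8]$ binary code by the standard method of \cite{BS83}. Such a code was discovered by Cheng and Sloane \cite{ChS}. We need some properties beyond its parameters, and so give a self-contained construction.

Divide the 32 coordinates into four blocks of 8. Label the places in a block by the vectors of $\FF_2^3$, and identify binary words with their supports. For a subset $x$ of a block with $|x|$ even, let $\tau(x)\in\FF_2^3$ be the sum of its elements. The map $\tau$ is linear. Its kernel is the $[8,4,4]$ Hamming code $H$, consisting of $0$, the all-ones word $\one$, and the 14 affine planes.

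Let $w_1,w_2,w_3$ be a basis of $\FF_2^3$ and $w_4=w_1+w_2+w_3$. Any three of the $w_i$ are independent. The sets $t_i=\{0\}\cup\{w_k:k\ne i\}$ have size 4, and $\tau(t_i)=w_i$. Let $C$ be the code generated by
\[
C_0=\{(h_1,h_2,h_3,h_4)\in H^4 : h_1+h_2+h_3+h_4\in\{0,\one\}\}
\]
together with
\[
g_1=(0,t_1,t_1,t_1),\quad g_2=(t_2,0,t_2,t_2),\quad g_3=(t_3,t_3,0,t_3),\quad g_4=(t_4,t_4,t_4,0).
\]
Every block of every codeword has even weight, and $C$ contains the all-ones word on each block.

\begin{lemma}\label{le1}
$C$ has dimension 17 and minimal weight 8. The words that vanish on the last block form a subcode of dimension 10, all of whose weights are divisible by 4.
\end{lemma}

\noindent{\bf Proof.}
Let $c=(c_1,c_2,c_3,c_4)=h+\sum y_kg_k$, with $h\in C_0$ and $y\in\FF_2^4$. Then $\tau(c_i)=\sum_{k\ne i}y_kw_k$, so
\begin{equation}\label{eq3}
\tau(c_i)=0\quad\mbox{if and only if}\quad y_k=0\mbox{ for all }k\ne i .
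\end{equation}
Thus the $g_k$ are independent modulo $C_0$. As $C_0$ has dimension $16-3=13$, $C$ has dimension 17. Suppose $c\neq0$. There are three cases.

If $y$ has weight at least 2, all four blocks are nonzero by (\ref{eq3}), and $|c|\ge8$.

If $y=0$, then $4$ divides $|c|$. Either every block is $0$ or $\one$, or at least two blocks are planes. So $|c|\ge8$.

If $y_i$ is the only nonzero coordinate of $y$, the three blocks other than $c_i$ are nonzero, and contribute at least 6 to the weight. Also $c_i=h_i\in H$, so $|c|\ge10$ unless $c_i=0$. If $c_i=0$ then $h'=\sum_{k\ne i}h_k$ is $0$ or $\one$, and
\[
|c|=\sum_{k\ne i}\bigl(|t_i|+|h_k|-2|t_i\cap h_k|\bigr)\equiv 2|t_i\cap h'|\equiv0\pmod 4 .
\]
Again $|c|\ge8$.

Finally, if $c_4=0$ then $y=(0,0,0,y_4)$ by (\ref{eq3}), and $h_4=0$. The cases above show that $4$ divides $|c|$. These words form a code of dimension $(12-3)+1=10$. \bsq

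We define $\La$ to be the set of vectors
\begin{equation}\label{eq4}
x=\varepsilon(1^{32})+2c+4z,\qquad \varepsilon\in\{0,1\},\ c\in C,\ z\in\ZZ^{32},\qquad \sum x_i\equiv4\varepsilon\pmod 8 ,
\end{equation}
where $c$ is read as a vector of 0's and 1's. Since $|c|$ is even, $\sum x_i$ is in any case a multiple of 4. The last condition therefore selects half of the vectors, and can be arranged by adding 4 to one coordinate if necessary.

\begin{lemma}\label{le2}
$\La$ is a lattice of minimal norm 32, and satisfies (a), (b) and (c).
\end{lemma}

\noindent{\bf Proof.}
The vectors with $\varepsilon=0$ form a lattice. Those with $\varepsilon=1$ form its translate by $(-3,1^{31})$, and twice this vector is of the first kind. So $\La$ is a lattice. A vector has norm at least 32 if $\varepsilon=1$, and also if $\varepsilon=0$ and $c\neq 0$, by Lemma~\ref{le1}. The remaining nonzero vectors are $4z$ with $\sum z_i$ even, and their least norm is 32.

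(a) The vectors of $L$ have $\varepsilon=0$ and $c_4=0$. So $L$ has index $2\cdot4^{24}/2^{10}=2^{39}$ in $\ZZ^{24}$.

(b) By Lemma~\ref{le1} the block $c_4$ takes $2^{17-10}$ values, which must be all the words of even weight. The congruence in (\ref{eq4}) can be arranged in the first coordinate. So $M$ consists of all $\varepsilon(1^8)+2c_4+4z$ with $|c_4|$ even and $z\in\ZZ^8$, as asserted.

(c) If $x$ lies over a vector $u$ with odd coordinates, its first 24 coordinates are odd too, and $|x|^2\ge|u|^2+24$. This is the first statement. Now let $u=(1^8)$, so that $c_4=0$. If the first 24 coordinates were all $\pm1$, the minus signs would occupy the support of $c$. Then $\sum x_i=32-2|c|\equiv0\pmod8$ by Lemma~\ref{le1}, contrary to (\ref{eq4}). So some $|x_i|\ge3$, and $|x|^2\ge40$. The same holds for $-u$, since $\La=-\La$. \bsq

\begin{lemma}\label{le3}
$F_{24+j}$ is a lattice. It consists of the vectors
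\[
x=\varepsilon(1^{24},0^j)+2c+4z,\qquad \varepsilon\in\{0,1\},\ z\in\ZZ^{24+j},\qquad \sum x_i\equiv4\varepsilon\pmod8 ,
\]
where $c$ is a word of $C$ that ends in $8-j$ zeros, with those zeros deleted.
\end{lemma}

\noindent{\bf Proof.}
The fold subtracts $\varepsilon(0^{24},1^8)$ from a vector (\ref{eq4}) and deletes the last $8-j$ coordinates, which have become zero. The coordinate sum is unchanged modulo 8, and this gives the stated description. The vectors with $\varepsilon=0$ form a lattice, and the others form a translate of it. Twice a vector of the second kind is of the first kind, because $(1^{24},0^8)\in C$. \bsq

The proof of Theorem~\ref{th2} is now complete.

\section{Can more translates be added?}

The lattice $\La$ has center density 2, which is less than the $3^{16}2^{-24}=2.565\ldots$ of $Q_{32}$. Both $\La$ and $F_{31}$ are unions of 32 translates of a simpler lattice, and one might hope to do better with more translates, not necessarily forming a group. We will show that, with the blocks kept in the same lattices, this cannot improve $F_{31}$ or reach the density of $Q_{32}$.

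Let $E$ be the lattice described in (b), which is $E_8$ scaled to have minimal norm 8. Let $D\cong2D_7$ be the sublattice on which the last coordinate vanishes, and let $N=2H+4\ZZ^8$. Then $E\supset N\supset 2E$, both indices being 16. Write $E'$ for $E$ in dimension 32 and for $D$ in dimension 31, and put
\[
\Gamma=\{(f_1,f_2,f_3,f_4)\in N^4 : f_4\in E',\ f_1+f_2+f_3+f_4\in 2E\}.
\]
Fundamental regions of $N$ and $N\cap D$ have volumes $2^{12}$ and $2^{11}$, so that of $\Gamma$ has volume $2^{52}$ or $2^{51}$. A union of $s$ cosets of $\Gamma$ with minimal squared distance 32 therefore has center density $s/16$ in dimension 32, and $s/2^{4.5}$ in dimension 31. Both $\La$ and $F_{31}$ lie between the appropriate $\Gamma$ and $E^3\times E'$.

\begin{theorem}\label{th3}
Let $P\subset E^3\times E'$ be a union of $s$ cosets of $\Gamma$, with minimal squared distance 32. Then $s\le32$ in dimension 31, and $s\le40$ in dimension 32. So the center density of $P$ is at most $\sqrt2$ or $5/2$, respectively.
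\end{theorem}

We use three standard properties of $E_8$ \cite[Chaps.~4, 6]{SPLAG}. The lattice $E$ has 240 vectors of norm 8, called roots. Every class of $E/2E$ contains a vector of norm at most 16. The form $\frac14\,x\cdot y \bmod 2$ is nondegenerate on $E/2E$.

All norms in $N$ are multiples of 16, so this form gives a perfect pairing between $G=E/N$ and $N/2E$. For nonzero $x\in G$ let $x^\perp$ be its annihilator in $N/2E$, a subgroup of order 8.

\begin{lemma}\label{le4}
The roots in a nonzero class $x\in G$ occupy 8 classes modulo $2E$, which form a coset of $x^\perp$. The lattice $D$ meets 8 classes of $G$, and in each nonzero one the roots of $D$ occupy 6 classes modulo $2E$.
\end{lemma}

\noindent{\bf Proof.}
If roots $r$ and $r'\ne\pm r$ are congruent modulo $N$, then $r\pm r'$ both have norm at least 16, so $r\cdot r'=0$. A class therefore contains at most 16 roots. Since $N$ contains none and $240=15\cdot16$, each nonzero class contains exactly 16. They form 8 pairs $\pm r$, which are distinct modulo $2E$ because $2E$ has minimal norm 32. As $r\cdot(r'-r)=-8$, their differences lie in $x^\perp$.

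The class modulo $N$ of a vector $2c+4z$ of $D$ is specified by $\tau(c)\in\FF_2^3$. Each nonzero value of $\tau$ is taken by four 2-element sets, of which three avoid the last coordinate. These support 12 roots. \bsq

To each coset of $\Gamma$ in $P$ we attach a {\em word} in $G^4$, by reducing its four blocks modulo $N$.

\begin{lemma}\label{le5}
If the words of two different cosets agree in one position, then they differ by one and the same nonzero element of $G$ in each of the other three.
\end{lemma}

\noindent{\bf Proof.}
Let $d$ be a difference of points from the two cosets, and $(x_1,\ldots,x_4)$ its reduction modulo $N$. Every vector of $d+\Gamma$ has norm at least 32. Fix a position $a\le3$. Without leaving $d+\Gamma$ we can add an element of $N$ (of $N\cap E'$, for the last block) to any other block, provided we subtract it from block $a$. We can also change block $a$ by any element of $2E$. So each block $b\ne a$ can be made zero if $x_b=0$, and a root if $x_b\neq0$. After that, block $a$ can be given norm at most 16.

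If two of the $x_b$ vanish, we choose $a$ from the other two positions and obtain a vector of norm at most $8+16$, which is impossible. So exactly one, say $x_i$, vanishes.

Suppose the other three are not all equal. Choose $a,b\ne i$ with $a\le 3$ and $x_a\ne x_b$. Make block $i$ zero and the remaining block other than $a,b$ a root. Now let block $b$ run through the available roots in its class. By Lemma~\ref{le4}, block $a$ then takes at least 6 values modulo $2E$, all in one coset of $x_b^\perp$. Since $x_a^\perp\cap x_b^\perp$ has order 4, these values meet both of the cosets of $x_a^\perp$ that make up $x_a$. One of those cosets consists of classes of roots. We obtain a vector of norm 24, again a contradiction. \bsq

\noindent{\bf Proof of Theorem~\ref{th3}.}
By Lemma~\ref{le5} the $s$ words are distinct. Replace each word $(x_1,\ldots,x_4)$ by $(y_1,\ldots,y_4)$, where $y_k=\sum_{m\ne k}x_m$. As $G$ is an elementary abelian 2-group, this map is an involution of $G^4$, and we get a set $Y$ of size $s$.

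If two words agree in position $i$, Lemma~\ref{le5} shows that they have the same $y_k$ for every $k\neq i$. So the set $Y_i$ obtained from $Y$ by deleting position $i$ is no larger than the set of values of $x_i$. Hence $|Y_i|\le16$, and in dimension 31 we have $|Y_4|\le8$ by Lemma~\ref{le4}. The Loomis--Whitney inequality \cite{LW} states that
\[
|Y|^3\le|Y_1|\,|Y_2|\,|Y_3|\,|Y_4|
\]
for every finite subset $Y$ of a product of four sets. Thus $s^3\le16^3\cdot8=32^3$ in dimension 31, and $s^3\le16^4<41^3$ in dimension 32. \bsq

So $F_{31}$ is optimal in this family. Theorem~\ref{th3} says nothing about packings outside the family, and we do not know whether some other fold improves on $Q_{32}$.

\end{document}
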